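\documentclass[11pt,twoside]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{parskip}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[An almost K\"ahler almost splitting theorem]{An almost K\"ahler Cheeger--Colding almost splitting theorem with applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

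\begin{document}
\begin{abstract}
We prove an almost splitting theorem for noncollapsed almost K\"ahler manifolds of almost nonnegative Ricci curvature, with no assumption on the Nijenhuis tensor. It contains the splitting theorem of Nguyen, Ning and Pusey-Nazzaro as a limiting case. The main tool is a uniform Poincar\'e lemma for one-forms, which also proves a conjecture of Honda and Mondino. We give applications to Gromov--Hausdorff limits of almost K\"ahler manifolds and to the Lefschetz property.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
The almost splitting theorem of Cheeger and Colding \cite{CC96} is the stable form of the Cheeger--Gromoll theorem \cite{CG71}. It says that a manifold of almost nonnegative Ricci curvature is Gromov--Hausdorff close to a product $\R\times Y$ near the midpoint of a long minimizing geodesic. On a K\"ahler manifold, $J$ carries almost parallel vector fields to almost parallel vector fields. Cheeger--Colding--Tian \cite[\S9]{CCT02} used this to show that the Euclidean factors of tangent cones of noncollapsed K\"ahler limits are complex.

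Nguyen, Ning and Pusey-Nazzaro \cite[Theorem 1]{NNP26} recently found that exact splitting does not require integrability. If a complete almost K\"ahler manifold has $\Ric\geq0$ and contains a line, then its universal cover is an almost K\"ahler product $\C\times X'$. Their proof uses the isometric flow of a parallel vector field, so it needs both hypotheses to hold exactly. Here we prove the stable form of their theorem. The curvature may be slightly negative, the line may be replaced by a long segment, and all hypotheses are imposed on a single ball. Nothing is assumed about $\nabla J$.

We write $(X,\omega,J,g)$ for an {\bf almost K\"ahler manifold}, so that $\omega=g(J\cdot,\cdot)$ is closed, and $\omega_0$ for the standard symplectic form on $\C^\ell$. Manifolds are connected but need not be complete. We call a ball {\bf $K$-controlled} if it has compact closure and $\Ric_g\geq-Kg$ on it.

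\begin{theorem}\label{thm:main}
For all $n\geq1$ and $v,\eps>0$ there is $\delta>0$ with the following property. Let $(X,\omega,J,g)$ be an almost K\"ahler manifold of dimension $2n$ such that $B_{1/\delta}(p)$ is $\delta$-controlled and $\vol B_1(p)\geq v$. Let $1\leq k\leq 2n$, and suppose that
\begin{itemize}[nosep]
\item $k=1$ and $p$ is the midpoint of a minimizing geodesic of length $1/\delta$, or
\item $B_{1/\delta}(p)$ is $\delta$-close, in the pointed Gromov--Hausdorff sense, to a ball of radius $1/\delta$ in $\R^k\times Y$ for some length space $Y$.
\end{itemize}
Then there are $R\in[2/\eps,1/\delta]$ and an integer $\ell\geq k/2$ such that the ball $B=B_{1/\eps}(\hat p)$ about a lift of $p$ in the universal cover of $B_R(p)$ carries a harmonic map
\[
w=(w_1+iw_2,\dots,w_{2\ell-1}+iw_{2\ell})\colon B\to\C^\ell
\]
which almost splits $g$, $J$ and $\omega$:
\begin{enumerate}
\item $w$ is the first component of an $\eps$-Gromov--Hausdorff approximation between $B$ and a ball of radius $1/\eps$ in a product $\C^\ell\times Z$, and
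\[
\int_B\Big(|\nabla^2w|^2+\sum_{a,b}\big|\langle dw_a,dw_b\rangle-\delta_{ab}\big|\Big)\leq\eps;
\]
\item $\int_B|dw\circ J-i\,dw|^2\leq\eps$;
\item $\omega=w^*\omega_0+\omega'$, where the closed form $\omega'$ satisfies $\sum_a\int_B|\iota_{\nabla w_a}\omega'|^2\leq\eps$.
\end{enumerate}
\end{theorem}

A complete almost K\"ahler manifold with $\Ric\geq0$ and a line satisfies the hypotheses for every $\delta$, with the fixed value $v=\vol B_1(p)$. Letting $\eps\to0$ gives back \cite[Theorem 1]{NNP26}; see Remark~\ref{rmk:recover}. The dependence of $\delta$ on $v$ cannot be removed, and the cover of the ball cannot be replaced by $X$ or by its universal cover; see Remark~\ref{rmk:sharp}.

\subsection{A Poincar\'e lemma for one-forms}
The proof of Theorem~\ref{thm:main} has two parts. If $u$ is an almost splitting function, we show that the one-form $J\,du$ is almost parallel. We must then find a function whose differential is close to $J\,du$, although we have no control of the injectivity radius or of the local topology. This is done by a purely Riemannian result.

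\begin{theorem}[Uniform Poincar\'e lemma]\label{thm:poincare}
For all $m\geq2$ and $v>0$ there is $C\geq1$ with the following property. Let $B_1(p)$ be a $1$-controlled ball in a Riemannian $m$-manifold, with $\vol B_1(p)\geq v$. Then for every smooth one-form $\beta$ on $B_1(p)$ and every $0<r\leq1/C$,
\[
\inf_{f\in C^\infty(B_r(p))}\|\beta-df\|_{L^2(B_r(p))}\leq Cr\,\|d\beta\|_{L^2(B_{Cr}(p))}.
\]
\end{theorem}

\begin{corollary}\label{cor:gap}
On a closed Riemannian $m$-manifold with $\Ric\geq-g$, $\diam\leq D$ and $\vol\geq v$, the first positive eigenvalue of the Hodge Laplacian on one-forms is at least $c(m,D,v)>0$.
\end{corollary}

Corollary~\ref{cor:gap} was conjectured by Honda and Mondino \cite{HM24}, who proved it for $m\leq4$ under a two-sided Ricci bound. Bhattacharya--Maity--Tiwari \cite{BMT26} obtained eigenvalue bounds from lower bounds on the Ricci curvature and the injectivity radius. We know of no earlier proof of the general case.

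\subsection{Limit spaces}
Since the splitting is stable, it passes to singular limits. For a noncollapsed Ricci limit space, let $\mathcal S^k$ be the set of points at which no tangent cone splits off $\R^{k+1}$ isometrically \cite{CC97}.

\begin{theorem}\label{thm:limits}
Let $Y$ be a pointed Gromov--Hausdorff limit of complete almost K\"ahler $2n$-manifolds $(X_j,p_j)$ with $\Ric_{g_j}\geq-K_jg_j$, $0\leq K_j\leq1$, and $\vol B_1(p_j)\geq v>0$.
\begin{enumerate}[nosep]
\item If $K_j\to0$ and $Y$ contains a line, then some covering space of $Y$ is isometric to a product $\C\times Z$.
\item The maximal Euclidean factor of every tangent cone of $Y$ has even dimension. In particular, $\mathcal S^{2k+1}=\mathcal S^{2k}$ for all $k\geq0$.
\end{enumerate}
\end{theorem}

Part (2) removes the integrability hypothesis from the result of Cheeger--Colding--Tian mentioned above.

\subsection{The Lefschetz property}
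Our last application is an obstruction to compatible metrics of almost nonnegative Ricci curvature.

\begin{theorem}\label{thm:lefschetz}
There is $\delta=\delta(n,D,v)>0$ such that, for every closed almost K\"ahler $2n$-manifold with $\diam\leq D$, $\vol\geq v$ and $\Ric_g\geq-\delta g$, the map
\[
[\omega]^{n-1}\smile\,\colon H^1(X;\R)\to H^{2n-1}(X;\R)
\]
is an isomorphism. In particular, $b_1(X)$ is even.
\end{theorem}

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects the known results that we use. Theorem~\ref{thm:poincare} and Corollary~\ref{cor:gap} are proved in Section~\ref{sec:poincare}, and Theorem~\ref{thm:main} in Section~\ref{sec:splitting}. Sections~\ref{sec:limits} and~\ref{sec:lefschetz} contain the proofs of Theorems~\ref{thm:limits} and~\ref{thm:lefschetz}.

\section{Riemannian preliminaries}\label{sec:prelim}
In this section and the next, $(M,g)$ is a Riemannian manifold of dimension $m\geq2$. We identify one-forms and vector fields by means of $g$. The results quoted here are local: their proofs take place in controlled balls and do not use completeness.

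\subsection{Volume comparison and analytic inequalities}
Let $\mathcal V_K(x,r)$ be the ratio of $\vol B_r(x)$ to the volume of an $r$-ball in the simply connected space form with $\Ric=-Kg$. By the Bishop--Gromov theorem, $\mathcal V_K(x,r)$ is at most $1$ and is nonincreasing in $r$ as long as $B_r(x)$ is $K$-controlled.

Suppose that $B_{5r}(x)$ is $K$-controlled, and let $\|\cdot\|_q$ be the $L^q$ norm on $B=B_r(x)$ for the volume measure normalized to have mass one. There are $q=q(m)>2$ and $C=C(m,Kr^2)$ such that
\begin{align}
\|f-f_B\|_2&\leq Cr\|df\|_2, \label{eq:poincare}\\
\|f\|_q&\leq C\big(\|f\|_2+r\|df\|_2\big)\quad\text{if $f$ has compact support in $B$}. \label{eq:sobolev}
\end{align}
Here $f_B$ is the mean of $f$; see \cite{Bus82,SC92}.

For a smooth function $h$, put $d\mu=e^{-h}d\!\vol$ and $d_h^*=d^*+\iota_{\nabla h}$. The weighted Bochner formula (see \cite[\S2]{Lot03}) states that every compactly supported Lipschitz one-form $\psi$ satisfies
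\begin{equation}\label{eq:bochner}
\int\big(|d\psi|^2+|d_h^*\psi|^2\big)\,d\mu=\int\big(|\nabla\psi|^2+(\Ric+\nabla^2h)(\psi,\psi)\big)\,d\mu.
\end{equation}

\subsection{The Cheeger--Colding theorems}
Consider pointed $m$-manifolds $(M_j,p_j)$ such that $B_{1/\delta_j}(p_j)$ is $\delta_j$-controlled, $\delta_j\to0$, and $\vol B_1(p_j)\geq v>0$. We call this a {\bf controlled sequence}. By Gromov's compactness theorem, it has a subsequence that converges in the pointed Gromov--Hausdorff sense.

\begin{definition}
Harmonic maps $u_j\colon B_{R_j}(p_j)\to\R^k$ with $u_j(p_j)=0$ and $R_j\to\infty$ are {\bf asymptotically splitting} if, for each fixed $\rho$,
\[
\int_{B_\rho(p_j)}\Big(|\nabla^2u_j|^2+\sum_{a,b}\big|\langle du_{j,a},du_{j,b}\rangle-\delta_{ab}\big|\Big)\longrightarrow0.
\]
\end{definition}

Such maps also satisfy
\begin{equation}\label{eq:gradient}
\limsup_{j\to\infty}\ \sup_{B_\rho(p_j)}|du_{j,a}|\leq1.
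\end{equation}
Indeed, by Bochner's formula, $f=(|du_{j,a}|^2-1)_++\delta_j$ is a weak solution of $\Delta f\geq-4f$, and the mean value inequality applies.

We use the almost splitting theorem in the following sequential form; see \cite{CC96} and \cite[\S1]{CN15}.

\begin{theorem}[Cheeger--Colding]\label{thm:CCsplit}
Let a controlled sequence converge to $Y$. If $Y$ contains a line, then it splits off $\R$ isometrically. If $Y$ splits off $\R^k$, then a subsequence carries asymptotically splitting maps to $\R^k$. Conversely, any asymptotically splitting maps to $\R^k$ subconverge, locally uniformly, to the first projection of an isometric splitting $Y\cong\R^k\times Z$.
\end{theorem}

We also need the estimate behind the theorem that almost volume cones are almost metric cones; see \cite[\S4]{CC96} and \cite[\S6]{CJN21}.

\begin{theorem}[Cheeger--Colding]\label{thm:CCcone}
Given $m$, $v>0$ and $R\geq1$, there is $L=L(m,v,R)$ such that for every $\tau>0$ the following holds for all sufficiently small $\kappa>0$. Suppose that $B_{1/\kappa}(y)$ is $K$-controlled and that
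\begin{equation}\label{eq:pinched}
K\leq\kappa^3,\qquad\vol B_1(y)\geq v,\qquad\mathcal V_K(y,1/\kappa)\geq(1-\kappa)\,\mathcal V_K(y,\kappa).
\end{equation}
Then there is a smooth function $h$ on $B_R(y)$ with
\[
\big|h-\tfrac12d(y,\cdot)^2\big|\leq1,\qquad|\nabla h|\leq L,\qquad\int_{B_R(y)}|\nabla^2h-g|^2\leq\tau\vol B_R(y).
\]
The threshold for $\kappa$ depends only on $m,v,R,\tau$.
\end{theorem}

The function $h$ solves $\Delta h=m$ on a larger ball, with the boundary values of $\frac12d(y,\cdot)^2$. Laplacian comparison and \eqref{eq:pinched} make the two functions close in $W^{1,2}$, and the Cheng--Yau gradient estimate makes them uniformly close. The Hessian bound comes from integrating the identity $\frac12\Delta(|\nabla h|^2-2h)=|\nabla^2h-g|^2+\Ric(\nabla h,\nabla h)$ against a cutoff function.

\subsection{Coverings and short loops}
If $\pi\colon\hat M\to M$ is a Riemannian covering and $\pi(\hat x)=x$, then
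\begin{equation}\label{eq:count}
\#\big(\pi^{-1}(x)\cap B_\rho(\hat x)\big)\cdot\vol B_\rho(x)\leq\vol B_{2\rho}(\hat x).
\end{equation}
To see this, join $x$ to $y\in B_\rho(x)$ by a path shorter than $\rho$. Its lifts from the points of $\pi^{-1}(x)\cap B_\rho(\hat x)$ end at distinct preimages of $y$ in $B_{2\rho}(\hat x)$. The next lemma is a form of an argument of Anderson \cite{And90}.

\begin{lemma}\label{lem:anderson}
There is $\Lambda=\Lambda(m,v)\geq2$ with the following property. Suppose that $\Lambda r\leq1$, that $B_{\Lambda r}(x)$ is $1$-controlled, and that $\vol B_s(x)\geq vs^m$ for all $s\leq\Lambda r$. Then every closed one-form on $B_{\Lambda r}(x)$ is exact on $B_r(x)$.
\end{lemma}

\begin{proof}
The group $\pi_1(B_r(x),x)$ is generated by loops shorter than $3r$. Suppose that the form has a nonzero period on such a loop. The powers of the loop are then distinct in $\pi_1(B_{\Lambda r}(x),x)$. Apply \eqref{eq:count} with $\rho=\Lambda r/2$ to the universal cover of $B_{\Lambda r}(x)$. Together with Bishop's inequality, this gives $(\Lambda/6)\,v\rho^m\leq C(m)\rho^m$, which is false for large $\Lambda$.
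\end{proof}

\section{A Poincar\'e lemma for one-forms}\label{sec:poincare}
Fix a smooth one-form $\beta$, defined near the closures of the balls under consideration, and set
\[
N(x,r)=\inf_{f\in C^\infty(B_r(x))}\|\beta-df\|_{L^2(B_r(x))},\qquad Q(x,r)=\|d\beta\|_{L^2(B_r(x))}.
\]
Both quantities are nondecreasing in $r$. We will show that, up to an error controlled by $Q$, the quantity $N$ decays faster than any power as the radius shrinks, whereas returning to the original radius costs only a fixed power.

\subsection{Decay on almost conical balls}
The first estimate uses a convex weight, as in Witten's deformation of the de Rham complex \cite{Wit82}, and a cutoff of Agmon type. Our weight is convex only in an integral sense, which we deal with by truncation.

\begin{lemma}\label{lem:decay}
Given $m$, $v>0$ and $R\geq8$, there is $\kappa\in(0,1/(5R))$ such that, if $B_{1/\kappa}(y)$ is $K$-controlled and \eqref{eq:pinched} holds, then
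\[
N(y,1)\leq30\,e^{-R/8}N(y,R)+30\,Q(y,R).
\]
\end{lemma}

\begin{proof}
Let $h$ be the function on $B=B_R(y)$ given by Theorem~\ref{thm:CCcone}, for a number $\tau\in(0,1)$ to be chosen, and put $E=\nabla^2h-g$. In this proof, $C$ depends only on $m,v,R$.

\emph{Step 1: $E$ is small as a quadratic form.} Normalize the volume of $B$ to be one. Let $\psi$ be a Lipschitz one-form with compact support in $B$ and $\int(|\psi|^2+|\nabla\psi|^2)=1$. For $t>0$, write
\[
\psi_1=\min(1,t/|\psi|)\,\psi,\qquad\psi_2=\psi-\psi_1.
\]
Since $|\psi_1|\leq t$, we have $|\int E(\psi,\psi_1)|\leq t\tau^{1/2}$. The form $\psi_2$ satisfies $|\psi_2|\leq|\psi|$ and $|\nabla\psi_2|\leq2|\nabla\psi|$, and both $\psi_2$ and $\nabla\psi_2$ vanish almost everywhere outside $\{|\psi|>t\}$. Integration by parts gives
\[
\int\nabla^2h(\psi,\psi_2)=-\int\big((\operatorname{div}\psi)\langle\nabla h,\psi_2\rangle+\langle\nabla h,\nabla_\psi\psi_2\rangle\big).
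\]
Using $|\nabla h|\leq L$, the Cauchy--Schwarz inequality, and \eqref{eq:sobolev} for $|\psi|$, we find
\[
\Big|\int E(\psi,\psi_2)\Big|\leq C\Big(\int_{\{|\psi|>t\}}|\psi|^2\Big)^{1/2}\leq C\Big(t^{2-q}\int|\psi|^q\Big)^{1/2}\leq Ct^{1-q/2}.
\]
Take $t=\tau^{-1/q}$. By homogeneity, every compactly supported Lipschitz $\psi$ satisfies
\[
\Big|\int E(\psi,\psi)\Big|\leq C\tau^{\frac12-\frac1q}\int\big(|\psi|^2+|\nabla\psi|^2\big).
\]
Replacing $\psi$ by $e^{-h/2}\psi$ gives the same inequality for $d\mu=e^{-h}d\!\vol$, with a larger $C$. Fix $\tau$ so that the resulting coefficient is at most $\frac14$, and then fix $\kappa<1/(5R)$ by Theorem~\ref{thm:CCcone}. Since $\Ric\geq-\frac14g$ and $\nabla^2h=g+E$, formula \eqref{eq:bochner} yields
\begin{equation}\label{eq:coercive}
\frac12\int|\psi|^2\,d\mu\leq\int\big(|d\psi|^2+|d_h^*\psi|^2\big)\,d\mu.
\end{equation}

\emph{Step 2: choice of gauge.} In $L^2(B,\mu)$, let $\gamma$ be the component of $\beta$ orthogonal to the closure of $\{df:f\in C^\infty(B),\ df\in L^2\}$. Then $d\gamma=d\beta$ and $d_h^*\gamma=0$ weakly, so $\gamma$ is smooth. It is an $L^2$ limit of forms $\beta-df$, and its weighted norm is the infimum of theirs. As $h\geq-1$, we obtain
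\begin{equation}\label{eq:gauge}
N(y,1)\leq\|\gamma\|_{L^2(B_1(y))},\qquad\int_B|\gamma|^2\,d\mu\leq e\,N(y,R)^2.
\end{equation}

\emph{Step 3: the cutoff.} Let $\phi=(e^{-d(y,\cdot)/4}-e^{-R/8})_+$. This function is supported in the closure of $B_{R/2}(y)$, and it satisfies $\phi\leq1$ and $|d\phi|^2\leq\frac18(\phi^2+e^{-R/4})$. For $\psi=\phi\gamma$,
\[
|d\psi|^2+|d_h^*\psi|^2=|\phi\,d\beta+d\phi\wedge\gamma|^2+\langle d\phi,\gamma\rangle^2\leq2|d\beta|^2+2|d\phi|^2|\gamma|^2.
\]
Substituting in \eqref{eq:coercive} and absorbing the term $\frac14\phi^2|\gamma|^2$, we get
\[
\int_B\phi^2|\gamma|^2\,d\mu\leq8\int_B|d\beta|^2\,d\mu+e^{-R/4}\int_B|\gamma|^2\,d\mu.
\]
On $B_1(y)$ we have $\phi\geq\frac13$ and $h\leq\frac32$. Hence \eqref{eq:gauge} gives
\[
N(y,1)^2\leq9e^{5/2}\big(8\,Q(y,R)^2+e^{-R/4}N(y,R)^2\big).
\]
Since $72e^{5/2}<900$, the lemma follows.
\end{proof}

\subsection{Gluing approximate primitives}
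The second estimate is a quantitative \v Cech--de Rham argument, of the kind used for eigenvalue bounds by McGowan \cite{McG93}. It makes no assumption on the topology of the balls in the cover.

\begin{lemma}\label{lem:glue}
Let $0<s\leq1$ and $s\leq\rho\leq\lambda s$, and suppose that $B_{10\rho}(x)$ is $1$-controlled. Put $U=B_\rho(x)$. Then
\[
\inf\big\{\|\beta-\zeta\|_{L^2(U)}:\zeta\in\Omega^1(U),\ d\zeta=0\big\}\leq C(m,\lambda)\sup_{y\in U}N(y,s).
\]
\end{lemma}

\begin{proof}
Let $S$ be any number larger than the supremum, and put $t=s/10$. Choose a maximal $t$-separated set $\{y_a\}\subset U$, and write $B_a=B_{2t}(y_a)$. By volume comparison, there are at most $C$ points $y_a$, and the volumes of $B_a$ and $B_{6t}(y_a)$ are comparable to $\vol U$. There is a smooth partition of unity $\{\chi_a\}$ on $U$, subordinate to $\{B_a\}$, with $|d\chi_a|\leq C/t$. Choose $f_a$ on $B_{10t}(y_a)$ with $\|\beta-df_a\|_{L^2(B_{10t}(y_a))}\leq S$.

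If $a<b$ and $B_a\cap B_b\neq\emptyset$, then $f_a-f_b$ is defined on $B_{6t}(y_a)$. Let $c_{ab}$ be its mean there, and set $c_{ba}=-c_{ab}$ and $c_{aa}=0$. By \eqref{eq:poincare},
\begin{equation}\label{eq:overlap}
\|f_a-f_b-c_{ab}\|_{L^2(B_{6t}(y_a))}\leq CtS.
\end{equation}
If $B_a$, $B_b$ and $B_e$ have a common point, each of the three balls used to define $c_{ab},c_{be},c_{ea}$ contains $B_a$. Adding the three estimates on $B_a$ gives
\[
|c_{ab}+c_{be}+c_{ea}|\leq CtS\,(\vol U)^{-1/2}.
\]
Thus $c$ is a real $1$-cochain with small coboundary on the nerve of $\{B_a\}$. On a fixed finite complex, the distance from a cochain to the space of cocycles is at most a constant times the norm of its coboundary. Only finitely many complexes can occur, because the number of vertices is bounded. There is therefore a cocycle $c'$ with
\begin{equation}\label{eq:cocycle}
|c_{ab}-c'_{ab}|\leq CtS\,(\vol U)^{-1/2}.
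\end{equation}

On $B_a\cap U$, define $F_a=\sum_b\chi_b(f_b+c'_{ab})$. The cocycle condition gives $F_a-F_e=c'_{ae}$ on overlaps, so the forms $dF_a$ define a closed form $\zeta$ on $U$. Since $\sum_bd\chi_b=0$, on $B_a\cap U$ we have
\[
\zeta-\beta=\sum_b\chi_b(df_b-\beta)-\sum_b(f_a-f_b-c'_{ab})\,d\chi_b.
\]
By \eqref{eq:overlap} and \eqref{eq:cocycle}, $\|\zeta-\beta\|_{L^2(U)}\leq CS$.
\end{proof}

\subsection{Iteration}
We combine the two lemmas by counting the scales at which a ball fails to be almost conical, as in the quantitative stratification of Cheeger--Naber \cite{CN13}.

\begin{proof}[Proof of Theorem~\ref{thm:poincare}]
All constants will depend only on $m$ and $v$. By volume comparison, there is $v'>0$ such that $\vol B_s(y)\geq v's^m$ for $y\in B_{1/4}(p)$ and $s\leq\frac12$. Let $\Lambda=\Lambda(m,v')$ be as in Lemma~\ref{lem:anderson}. Call $(x,r)$ \emph{admissible} if $d(p,x)+20\Lambda r\leq\frac14$. In that case $(y,r/2)$ is admissible for every $y\in B_{2\Lambda r}(x)$.

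Let $(x,r)$ be admissible. Apply Lemma~\ref{lem:glue} with $\rho=\Lambda r$ and $s=r/2$. The closed forms it produces are exact on $B_r(x)$ by Lemma~\ref{lem:anderson}. So there is $A\geq2$ with
\[
N(x,r)\leq A\sup_{y\in B_{\Lambda r}(x)}N(y,r/2).
\]
Iterating, we obtain for every $l\geq1$
\begin{equation}\label{eq:up}
N(x,r)\leq A^l\sup_{y\in B_{2\Lambda r}(x)}N(y,2^{-l}r).
\end{equation}
Choose an integer $a\geq3$ so large that $R=2^a$ satisfies
\begin{equation}\label{eq:eta}
\eta:=30\,e^{-R/8}\leq\tfrac12A^{-a}.
\end{equation}
Let $\kappa$ be given by Lemma~\ref{lem:decay} for $m,v',R$.

Fix $y\in B_{2\Lambda r}(x)$ and set $s_j=R^{-j}r/2$. Call $j\geq1$ \emph{good} if
\[
s_j\leq\kappa^2\quad\text{and}\quad\mathcal V_1(y,s_j/\kappa)\geq(1-\kappa)\,\mathcal V_1(y,\kappa s_j).
\]
The first condition fails for a bounded number of indices. For the other indices, the intervals $[\kappa s_j,s_j/\kappa]$ lie in $(0,\frac12]$ and have bounded overlap. The function $\log\mathcal V_1(y,\cdot)$ is monotone and uniformly bounded on $(0,\frac12]$. Hence all but at most $b$ indices are good, where $b=b(m,v)$ does not depend on $y$ or $r$.

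If $j$ is good, Lemma~\ref{lem:decay} applies to the metric $s_j^{-2}g$. In the original metric it reads
\[
N(y,s_j)\leq\eta\,N(y,s_{j-1})+30\,s_j\,Q(y,s_{j-1}).
\]
For the remaining indices we use $N(y,s_j)\leq N(y,s_{j-1})$. Since $\eta<1$ and $\sum_js_j\leq r$, for every $k\geq1$ we get
\[
N(y,s_k)\leq\eta^{k-b}N(y,r/2)+30\,r\,Q(x,3\Lambda r).
\]
Insert this in \eqref{eq:up} with $l=ak+1$. By \eqref{eq:eta}, $A^{ak+1}\eta^{k-b}\leq2^{-k}A\eta^{-b}$, and we fix $k$ so that this is at most $\frac12$. Every admissible pair then satisfies
\begin{equation}\label{eq:absorb}
N(x,r)\leq\frac12\sup_{y\in B_{2\Lambda r}(x)}N(y,r/2)+C'r\,Q(x,3\Lambda r).
\end{equation}

Finally, let $r\leq1/(80\Lambda)$ and apply \eqref{eq:absorb} repeatedly, starting from $(p,r)$. All the balls on which $N$ and $Q$ are evaluated lie in $B_{4\Lambda r}(p)$. After $l$ steps,
\[
N(p,r)\leq2^{-l}\|\beta\|_{L^2(B_{4\Lambda r}(p))}+2C'r\,Q(p,4\Lambda r).
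\]
Let $l\to\infty$ and take $C=\max(80\Lambda,2C')$.
\end{proof}

On large balls, closed forms take the place of exact ones.

\begin{corollary}\label{cor:closed}
Let $\rho\geq1$. If $B_{10\rho}(p)$ is $1$-controlled and $\vol B_1(p)\geq v$, then
\[
\inf\big\{\|\beta-\zeta\|_{L^2(B_\rho(p))}:\zeta\in\Omega^1(B_\rho(p)),\ d\zeta=0\big\}\leq C(m,v,\rho)\,\|d\beta\|_{L^2(B_{2\rho}(p))}.
\]
\end{corollary}

\begin{proof}
The unit balls centered in $B_\rho(p)$ have volume at least $c(m,v,\rho)>0$. By Theorem~\ref{thm:poincare}, there is $s=s(m,v,\rho)\in(0,1]$ with $N(y,s)\leq Q(y,1)\leq Q(p,2\rho)$ for all $y\in B_\rho(p)$. Now apply Lemma~\ref{lem:glue}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Volume comparison bounds $\vol B_1(p)$ from below. Take $\rho=D+1$ in Corollary~\ref{cor:closed}, so that $B_\rho(p)=M$. We obtain
\begin{equation}\label{eq:gap}
\|\beta\|_{L^2}\leq C(m,D,v)\,\|d\beta\|_{L^2}\quad\text{if $\beta$ is orthogonal to all closed one-forms.}
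\end{equation}
This bounds the eigenvalues on coexact one-forms from below. The eigenvalues on exact one-forms are the positive eigenvalues on functions, which are bounded below by \eqref{eq:poincare}.
\end{proof}

\section{Almost splitting for almost K\"ahler manifolds}\label{sec:splitting}
For a one-form $\theta$ dual to a vector field $V$, write $J\theta=\iota_V\omega=-\theta\circ J$ for the form dual to $JV$.

\subsection{The conjugate of a harmonic one-form}
Although $\nabla(J\theta)$ involves $\nabla J$, it can be estimated in $L^2$ by $\nabla\theta$ and a lower Ricci bound. The next lemma is a quantitative version of the lemma in \cite[\S3]{NNP26} that $J$ preserves parallel fields when $\Ric\geq0$, and the idea of applying Bochner's formula to $J\theta$ is taken from there. In place of an isometric flow we use the type decomposition of $\mathscr L_V\omega$ and Weil's identity. Xie \cite[\S3]{Xie26} uses these two ingredients for the potential of a shrinking Ricci soliton.

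\begin{lemma}\label{lem:conjugate}
Let $\theta$ be a closed and coclosed one-form on an almost K\"ahler manifold, and put $\alpha=J\theta$. Let $\sigma$ be the $J$-invariant part of $d\alpha$. Then
\begin{equation}\label{eq:identity}
d^*\alpha=0,\qquad d^*d\alpha=2\,d^*\sigma,\qquad|\sigma|^2\leq2|\nabla\theta|^2.
\end{equation}
Moreover, for every compactly supported Lipschitz function $\phi\geq0$,
\begin{equation}\label{eq:key}
\int\phi^2\big(|\nabla\alpha|^2+\Ric(\alpha,\alpha)\big)\leq4\int\phi^2|\nabla\theta|^2+8\int\phi\,|d\phi|\,|\theta|\,|\nabla\theta|.
\end{equation}
\end{lemma}

\begin{proof}
Let $V$ be dual to $\theta$. The endomorphism $H=\nabla V$ is symmetric and trace-free. Because $*\omega=\omega^{n-1}/(n-1)!$, every one-form $\zeta$ satisfies
\begin{equation}\label{eq:pairing}
\langle\alpha,\zeta\rangle\,d\!\vol=\langle\theta\wedge\zeta,\omega\rangle\,d\!\vol=\theta\wedge\zeta\wedge\frac{\omega^{n-1}}{(n-1)!}.
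\end{equation}
Thus $*\alpha=-\theta\wedge\omega^{n-1}/(n-1)!$ is closed, that is, $d^*\alpha=0$.

By Cartan's formula,
\[
d\alpha=\mathscr L_V\omega=\nabla_V\omega+g\big((JH+HJ)\,\cdot\,,\cdot\big).
\]
The endomorphism $\nabla_VJ$ anticommutes with $J$, while $JH+HJ$ commutes with $J$. So the first term is $J$-anti-invariant and the second is $\sigma$. It follows that $|\sigma|^2=\frac12|JH+HJ|^2\leq2|H|^2$ and $\langle\sigma,\omega\rangle=\operatorname{tr}H=0$.

If $n=1$, both terms vanish and \eqref{eq:identity} is clear. If $n\geq2$, Weil's identity for primitive two-forms \cite[Proposition 1.2.31]{Huy05} gives
\[
*\nabla_V\omega=\nabla_V\omega\wedge\frac{\omega^{n-2}}{(n-2)!},\qquad*\sigma=-\sigma\wedge\frac{\omega^{n-2}}{(n-2)!}.
\]
Therefore
\[
*(d\alpha-2\sigma)=*(\nabla_V\omega-\sigma)=d\alpha\wedge\frac{\omega^{n-2}}{(n-2)!}.
\]
The right side is closed, which proves \eqref{eq:identity}.

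Since $|\alpha|=|V|$, Bochner's formula for $\alpha$ now reads
\[
|\nabla\alpha|^2+\Ric(\alpha,\alpha)=\tfrac12\Delta|V|^2+2\langle d^*\sigma,\alpha\rangle.
\]
Multiply by $\phi^2$ and integrate by parts. Using $\langle\sigma,d\alpha\rangle=|\sigma|^2$, the right side becomes
\[
-2\int\phi\,\langle HV,\nabla\phi\rangle+2\int\phi^2|\sigma|^2+4\int\phi\,\langle\sigma,d\phi\wedge\alpha\rangle.
\]
As $|\sigma|\leq\sqrt2\,|H|$ and $2+4\sqrt2<8$, this gives \eqref{eq:key}.
\end{proof}

\subsection{Proof of the main theorem}
We first construct the differential of the map $w$. This step requires no covering.

\begin{proposition}\label{prop:forms}
Let a controlled sequence of almost K\"ahler manifolds $(X_j,p_j)$ converge to a space that splits off $\R^k$, where $k\geq1$. After passing to a subsequence, there are an integer $\ell\geq k/2$, radii $R_j\to\infty$ with $R_j\leq1/\delta_j$, and closed and coclosed one-forms $\zeta_{j,1},\dots,\zeta_{j,2\ell}$ on $B_{R_j}(p_j)$ such that, for each fixed $\rho$,
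\begin{equation}\label{eq:forms}
\int_{B_\rho(p_j)}\Big(\sum_a|\nabla\zeta_{j,a}|^2+\sum_{a,b}\big|\langle\zeta_{j,a},\zeta_{j,b}\rangle-\delta_{ab}\big|+\sum_{c=1}^\ell|\zeta_{j,2c}-J\zeta_{j,2c-1}|^2\Big)\longrightarrow0.
\end{equation}
\end{proposition}

\begin{proof}
We omit the index $j$ and write $B_\rho=B_\rho(p_j)$. Theorem~\ref{thm:CCsplit} provides asymptotically splitting maps $u=(u_1,\dots,u_k)$. Put $\alpha_a=J\,du_a$. By \eqref{eq:key}, \eqref{eq:gradient} and $\Ric\geq-\delta_jg$,
\begin{equation}\label{eq:parallel}
\|\nabla\alpha_a\|_{L^2(B_\rho)}\longrightarrow0\quad\text{for each fixed }\rho.
\end{equation}

Fix $R\geq2$. Let $\alpha_a'$ be the orthogonal projection of $\alpha_a$ onto the space of weakly closed forms in $L^2(B_R)$, and let $\xi_a=\alpha_a-\alpha_a'$. By Corollary~\ref{cor:closed} and \eqref{eq:parallel}, $\|\xi_a\|_{L^2(B_R)}\to0$. Since $\xi_a$ is orthogonal to $df$ for $f\in C_c^\infty(B_R)$, it is coclosed. So is $\alpha_a$, by \eqref{eq:identity}. Hence $\alpha_a'$ is closed and coclosed, and in particular smooth.

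Apply \eqref{eq:bochner} with $h=0$ to $\phi\,\xi_a$, where $0\leq\phi\leq1$ has compact support in $B_R$, equals $1$ on $B_{R-1}$, and has $|d\phi|\leq2$. As $d\xi_a=d\alpha_a$, we get
\[
\int_{B_{R-1}}|\nabla\xi_a|^2\leq\int_{B_R}\big(2|d\alpha_a|^2+(8+\delta_j)|\xi_a|^2\big)\longrightarrow0.
\]
By a diagonal argument, we may let $R=R_j$ tend to infinity so slowly that $R_j\leq1/\delta_j$ and
\begin{equation}\label{eq:xi}
\int_{B_{R_j-1}}\big(|\xi_a|^2+|\nabla\xi_a|^2\big)\longrightarrow0.
\end{equation}

It remains to select an almost unitary frame. For $z=x+iy\in\C^k$, define
\[
\Theta(z)=\sum_a(x_a\,du_a+y_a\alpha_a),\qquad\Theta'(z)=\sum_a(x_a\,du_a+y_a\alpha_a').
\]
Then $\Theta(iz)=J\Theta(z)$. On each $B_\rho$, the functions $\langle\Theta(z),\Theta(z')\rangle$ are uniformly bounded, and their gradients tend to zero in $L^2$. By \eqref{eq:poincare}, after passing to a subsequence there are constants $G(z,z')$ with
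\[
\big\|\langle\Theta(z),\Theta(z')\rangle-G(z,z')\big\|_{L^2(B_\rho)}\longrightarrow0.
\]
These constants do not depend on $\rho\geq1$, because $\vol B_1\geq v$.

The real bilinear form $G$ is symmetric, positive semidefinite and invariant under multiplication by $i$. On $\R^k$ it is the Euclidean inner product. Its kernel is therefore a complex subspace that meets $\R^k$ trivially. So $\C^k/\ker G$ is a Hermitian vector space of some complex dimension $\ell$ with $2\ell\geq k$. Choose $z_1,\dots,z_\ell\in\C^k$ representing a unitary basis, and set
\[
\zeta_{2c-1}=\Theta'(z_c),\qquad\zeta_{2c}=\Theta'(iz_c).
\]
These forms are closed and coclosed. With $\Theta$ in place of $\Theta'$, \eqref{eq:forms} holds by \eqref{eq:parallel} and the choice of the $z_c$. By \eqref{eq:xi}, it holds for $\Theta'$ too.
\end{proof}

\begin{lemma}\label{lem:lift}
In Proposition~\ref{prop:forms}, let $\pi_j\colon(\hat X_j,\hat p_j)\to(B_{R_j}(p_j),p_j)$ be any connected Riemannian coverings on which the forms $\zeta_{j,a}$ become exact. Write $\pi_j^*\zeta_{j,a}=dw_{j,a}$ with $w_{j,a}(\hat p_j)=0$. Then \eqref{eq:forms} holds for the forms $dw_{j,a}$ on $B_\rho(\hat p_j)$. A subsequence of $(\hat X_j,\hat p_j)$ converges to a product $\C^\ell\times Z$, and the maps $w_j$ converge to the first projection.
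\end{lemma}

\begin{proof}
The ball $B_{R_j/2}(\hat p_j)$ is $\delta_j$-controlled and $\vol B_1(\hat p_j)\geq v$, so the covers form a controlled sequence. Fix $\rho\geq1$. Let $\hat x\in B_\rho(\hat p_j)$ and $x=\pi_j(\hat x)$. All preimages of $x$ in $B_\rho(\hat p_j)$ lie in $B_{2\rho}(\hat x)$, and $B_{2\rho}(x)\supset B_1(p_j)$. For large $j$, their number is at most $C(n,\rho)/v$, by \eqref{eq:count} and Bishop's inequality. Hence the integral in \eqref{eq:forms} grows by at most this factor when lifted. The maps $w_j$ are harmonic, because the forms are coclosed. They are thus asymptotically splitting, and Theorem~\ref{thm:CCsplit} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the theorem fails for some $n,v,\eps$. Then there are counterexamples $(X_j,p_j)$ with $\delta_j\to0$ and a common value of $k$. They form a controlled sequence, which we may assume to converge. Under either hypothesis the limit splits off $\R^k$; in the first case this is because it contains a line.

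Apply Proposition~\ref{prop:forms}, and then Lemma~\ref{lem:lift} with the universal covers of the balls $B_{R_j}(p_j)$. For large $j$ we have $R_j\geq2/\eps$, and $w=w_j$ satisfies (1). Put $e_c=dw_{2c}-J\,dw_{2c-1}$. These forms tend to zero in $L^2(B)$. The $c$-th component of $dw\circ J-i\,dw$ is $e_c-iJe_c$, so (2) holds for large $j$.

For (3), the Gram matrix $\langle dw_a,dw_b\rangle$ is uniformly bounded on $B$ by \eqref{eq:gradient}, so it tends to the identity in $L^2(B)$. We have
\[
\iota_{\nabla w_a}\omega'=J\,dw_a-\sum_c\big(\langle dw_a,dw_{2c-1}\rangle\,dw_{2c}-\langle dw_a,dw_{2c}\rangle\,dw_{2c-1}\big).
\]
Up to terms that tend to zero in $L^2(B)$, this equals $-e_c$ if $a=2c-1$ and $Je_c$ if $a=2c$. So (3) also holds for large $j$, a contradiction.
\end{proof}

\begin{remark}[The exact case]\label{rmk:recover}
Let $X$ be complete with $\Ric\geq0$, and let $p$ lie on a line. Let $\Omega$ be a compact connected smooth domain in the universal cover $\overline X$, containing a fixed lift of $p$. The group $\pi_1(\Omega)$ is finitely generated, so its image in $\pi_1(B_R(p))$ is trivial for large $R$. For small $\eps$, the projection $\Omega\to X$ therefore lifts to the ball $B$ of Theorem~\ref{thm:main}. The lift is injective, because its composition with the natural map $B\to\overline X$ is the inclusion.

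Pull back $w_1,w_2$ and let $\eps\to0$. By interior estimates for harmonic functions, after subtracting constants a subsequence converges to functions $s,t$ on $\overline X$. Their differentials are parallel and orthonormal, and $dt=J\,ds$. The flows of $\nabla s$ and $\nabla t$ split the metric. They preserve $\omega$, since $\iota_{\nabla s}\omega=dt$ and $\iota_{\nabla t}\omega=-ds$. Thus $\overline X$ is an almost K\"ahler product $\C\times X'$, which is \cite[Theorem 1]{NNP26}.
\end{remark}

\begin{remark}[Necessity of the hypotheses]\label{rmk:sharp}
The flat cylinder $\R\times S^1$ shows that a covering is needed. A long cylinder closed off by two convex caps is simply connected, so the universal cover of $X$ itself does not suffice.

To see that the volume bound is needed, let $\lambda$ be a connection form for the Hopf fibration $S^3\to S^2$, scaled so that $d\lambda$ is the pullback of the area form of the unit sphere. On $\{|r|<1/(2\tau)\}\times S^3$, consider the compatible pair
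\[
g_\tau=dr^2+\tau^2\lambda^2+(1+\tau r)g_{S^2},\qquad\omega_\tau=d\big((1+\tau r)\lambda\big).
\]
Locally $\tau\lambda=dt+\tau A$ for a fixed one-form $A$ on an open subset of $S^2$. In such coordinates, $g_\tau$ tends smoothly to the product metric of $\R^2\times S^2$ as $\tau\to0$, uniformly for bounded $r$. Globally the Hopf fibers shrink, and the manifolds, based at $r=0$, converge to $\R\times S^2$. For any $\delta$, all hypotheses of Theorem~\ref{thm:main} with $k=1$ thus hold for small $\tau$, except the volume bound. For small $\eps$ and $\tau$, and $R\geq2/\eps$, the ball $B_R(p)$ contains the simply connected set $\{|r|<1/\eps+1\}$. Hence $B_{1/\eps}(\hat p)$ is a copy of $B_{1/\eps}(p)$. Since $\R\times S^2$ does not split off $\C$, conclusion (1) fails.
\end{remark}

\section{Limits of almost K\"ahler manifolds}\label{sec:limits}
Both parts of Theorem~\ref{thm:limits} follow from Proposition~\ref{prop:forms}, once we know where its forms are exact.

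\begin{proof}[Proof of Theorem~\ref{thm:limits}]
(1) By Theorem~\ref{thm:CCsplit}, Proposition~\ref{prop:forms} applies with $k=1$. Let $\pi_j\colon\hat X_j\to B_{R_j}(p_j)$ be the covering that corresponds to the subgroup of loops on which all the $\zeta_{j,a}$ have zero period. By Lemma~\ref{lem:lift}, a subsequence of these covers converges to a product $\C\times Z$. We may assume that the $1$-Lipschitz maps $\pi_j$ converge to a map $\pi\colon\C\times Z\to Y$. It is onto, because $\pi_j$ maps $B_\rho(\hat p_j)$ onto $B_\rho(p_j)$ for $\rho\leq R_j$.

Fix $\rho$. By volume comparison and Lemma~\ref{lem:anderson}, there is $r=r(n,v,\rho)>0$ such that, for large $j$ and all $x\in B_\rho(p_j)$, the forms $\zeta_{j,a}$ are exact on $B_{4r}(x)$. That ball is then evenly covered. So $\pi_j$ maps $B_r(\hat x)$ isometrically onto $B_r(x)$ for every lift $\hat x$ of $x$. This property passes to the limit, with a radius that is uniform over bounded subsets of $Y$. Hence $\pi$ is a locally isometric covering map.

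(2) Let $T$ be a tangent cone of $Y$, and let $k$ be the largest integer such that $T$ splits off $\R^k$. We may assume that $k\geq1$. By a diagonal argument, $T$ is the limit of a controlled sequence $(X_j',x_j)$ of rescalings of the given manifolds. These are almost K\"ahler once $\omega$ is rescaled with $g$. Volume comparison before rescaling gives $v'>0$ and $L_j\to\infty$ with $\vol B_s(x_j)\geq v's^{2n}$ for $s\leq L_j$.

Apply Proposition~\ref{prop:forms}. By decreasing $R_j$, we can arrange that $R_j\leq L_j$ and $\delta_jR_j^2\leq1$, while still $R_j\to\infty$. Lemma~\ref{lem:anderson}, applied after multiplying the metric by $R_j^{-2}$, shows that the $\zeta_{j,a}$ are exact on $B_{R_j/\Lambda}(x_j)$. Their primitives are asymptotically splitting maps to $\R^{2\ell}$ on the manifolds $X_j'$ themselves. By Theorem~\ref{thm:CCsplit}, $T$ splits off $\R^{2\ell}$. Since $2\ell\geq k$ and $k$ is maximal, $k=2\ell$. The equality of the strata follows from their definition.
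\end{proof}

\begin{remark}
The proof of (2) applies without change to the tangent cones at infinity of a complete almost K\"ahler manifold with $\Ric\geq0$ and Euclidean volume growth.
\end{remark}

\section{The Lefschetz property}\label{sec:lefschetz}
On a closed manifold, a class in the kernel of the Lefschetz map yields a test form for the first coexact eigenvalue. We compare its Rayleigh quotient with the gap of Corollary~\ref{cor:gap}.

\begin{proof}[Proof of Theorem~\ref{thm:lefschetz}]
Assume that $\delta\leq1$, and let $\theta$ be a harmonic one-form with $[\theta]\smile[\omega]^{n-1}=0$. By \eqref{eq:pairing}, $\alpha=J\theta$ is orthogonal in $L^2$ to every closed one-form. By \eqref{eq:identity} and Bochner's formula for $\theta$,
\[
\int|d\alpha|^2=2\int\langle\sigma,d\alpha\rangle=2\int|\sigma|^2\leq4\int|\nabla\theta|^2=-4\int\Ric(\theta,\theta)\leq4\delta\int|\alpha|^2.
\]
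Together with \eqref{eq:gap}, this gives $\|\alpha\|_{L^2}\leq2C\sqrt\delta\,\|\alpha\|_{L^2}$. If $\delta<1/(4C^2)$, then $\theta=0$. The Lefschetz map is thus injective, and it is bijective by Poincar\'e duality. The skew form $([\theta],[\zeta])\mapsto\int\theta\wedge\zeta\wedge\omega^{n-1}$ on $H^1(X;\R)$ is then nondegenerate, so $b_1(X)$ is even.
\end{proof}

\begin{remark}
The volume bound is needed here too. The Kodaira--Thurston manifold has $b_1=3$, and it has a coframe in which $e^1,e^2,e^4$ are closed and $de^3=-e^1\wedge e^2$. The metric with orthonormal coframe $e^1,e^2,\tau e^3,e^4$ is compatible with the symplectic form $\tau e^1\wedge e^3+e^2\wedge e^4$. As $\tau\to0$, its diameter stays bounded and its curvature is $O(\tau^2)$.
\end{remark}

\end{document}
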